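# The motion of a disordered suspension of rigid tracers at fixed volume fraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study any number of neutrally buoyant rigid bodies of size $r$ and smooth shape, translating and rotating freely in a Navier–Stokes fluid in $\mathbb R^2$ or $\mathbb R^3$. Apart from an initial separation, their arrangement is arbitrary. We show that the strong solution exists and that every body stays close to a fluid particle trajectory, with bounds independent of the number of bodies. We then let $r\to0$ with the volume fraction and the particle Reynolds number fixed. The velocity converges to a solution of the Euler equations. For stationary ergodic arrangements, among others, the first correction is governed by Batchelor's bulk stress for an infinite moving suspension, which we construct and show to be unique. These results hold for a short time at any concentration at which the bodies are separated, and for any given time if the concentration and the particle Reynolds number are small.

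## 1. Introduction

A flow that is measured with tracers is seeded at a given concentration, so the number of tracers grows like $r^{-d}$ as their size $r$ decreases. To justify the measurement one has to show that each tracer follows the flow in the presence of all the others, and to determine how together they change it. We address both questions without letting the concentration tend to zero.

We consider a fluid of density $1$ and viscosity $\nu$ in $\mathbb R^d$, $d=2,3$, containing $N$ rigid bodies of density $1$,
$$B_k(t)=h_k(t)+rQ_k(t)S_k,\qquad Q_k(t)\in SO(d).$$
The shapes $S_k$ belong to a fixed finite family $\mathcal S$. Each is the closure of a domain with smooth connected boundary, lies in the closed unit ball, and has its centre of mass at the origin. The equations of motion are
$$\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=0,\quad \nabla\cdot u=0\qquad\text{outside }\textstyle\bigcup_kB_k(t),\tag{1}$$
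$$u=u_k:=\dot h_k+\dot Q_kQ_k^T(x-h_k)\qquad\text{on }B_k(t),\tag{2}$$
$$\int_{B_k}(\partial_tu+u\cdot\nabla u)\cdot\xi=\int_{\partial B_k}(2\nu Du-p\,\mathrm{Id})\mathbf n\cdot\xi\qquad\text{for every rigid field }\xi.\tag{3}$$
Here $u$ is continuous across $\partial B_k$, $Du$ is the symmetric gradient, and $\mathbf n$ points into the fluid. Equation (3) is the balance of linear and angular momentum.

Dashti & Robinson (2011) showed that one non-rotating disc follows a fluid particle as $r\to0$, and left open the cases of rotation and of several bodies. The problem of one body was taken further by Lacave & Takahashi (2017), He & Iftimie (2021) and Bravin & Nečasová (2022). Feireisl, Roy & Zarnescu (2022) allow $N\sim|\log r|$ bodies. Bravin, Feireisl, Roy & Zarnescu (2026) show in three dimensions that, up to logarithms, $r^{-3/5}$ balls do not affect the fluid and $r^{-2/5}$ balls follow it. They allow collisions and other densities, which we do not.

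For well separated particles in a fluid without inertia, much larger numbers can be treated (Jabin & Otto 2004; Höfer & Schubert 2021; Duerinckx 2023). The last two papers obtain Einstein's correction to the viscosity, provided that $\phi\log N$ is small, where $\phi$ is the volume fraction. At fixed $\phi$, Duerinckx & Gloria (2021) homogenise a random suspension whose positions are given. Duerinckx (2023) points out that coupling homogenisation with the motion of the particles is an open problem.

In this paper we solve that problem at finite particle Reynolds number, which is the regime of Batchelor (1970) and of the simulations of Haddadi & Morris (2014). Let $U$ be the flow without particles, let $M$ bound its gradient, and let $\eta=(\nu/M)^{1/2}$ be the corresponding Kolmogorov length. We prove that if
$$r/\eta\quad\text{and}\quad\phi\log(2+\eta/r)$$
are small, then every body stays within $C(r+\phi\eta)$ of its fluid trajectory. Neither $N$ nor the size of the flow enters. For a short time no smallness is needed. For $\nu$ proportional to $r^2$ and $N\sim r^{-d}$ we then obtain the weak expansion
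$$u=U^0+\nu u_1+o(\nu).$$
Here $U^0$ solves the Euler equations, and $u_1$ is driven by a stress that depends on the history of $\nabla U^0$ and on the initial statistics of the particles.

The factor $\log N$ arises because the Stokes strain produced by one particle decays like $|x|^{-d}$. Inertia screens this strain beyond the distance $\eta$, a length familiar from the formal expansions of Saffman (1965) and Lin, Peery & Schowalter (1970). To use this in the nonlinear problem, we represent each body by a force with zero resultant and zero torque. We bound these forces by a weighted estimate for the high frequencies of $u-U$, and we bound the low frequencies by the heat kernel carried along the flow.

Section 2 gives the setting, and Section 3 the weighted estimate. In Section 4 we prove the uniform bounds and the result on trajectories (Theorem 2). In Section 5 we construct the infinite suspension and prove its uniqueness. In Section 6 we identify the limiting equations (Theorem 3) and recover Einstein's formula.

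## 2. Preliminaries

A strong solution has $u\in C([0,T];H^1(\mathbb R^d))$ and $h_k,Q_k\in H^2(0,T)$, with disjoint bodies, and $\partial_tu,\nabla^2u,\nabla p$ are square integrable over the fluid region. We use the standard local theory.

**Theorem 1** (Cumsille & Takahashi 2008). *Let the bodies be disjoint, and let $u(0)\in H^1$ be divergence-free and rigid on each of them. Then (1)–(3) has a unique local strong solution. It can be continued as long as $\|u\|_{H^1}$ is bounded and the gaps between the bodies are bounded below.*

That paper treats $N=1$. The proof is a contraction argument with two ingredients: a change of variables that is rigid near the body, and $L^2$ maximal regularity for the self-adjoint operator defined by $\int Du:Dv$ on divergence-free fields rigid on the body. For fixed $N$ one makes the change of variables separately near each body, and the argument is the same. Its constants depend on $N$.

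The reference flow $U\in C^1([0,T];H^m)$, for all $m$, solves the Navier–Stokes equations in $\mathbb R^d$ with pressure $P$ and flow map $X$. We assume that
$$|\nabla U|+r|\nabla^2U|+\frac{r^2}{\nu}|\nabla(\partial_tU+U\cdot\nabla U)|\le M.\tag{4}$$
The initial velocity is rigid on the bodies and has the form
$$u(0)=U(0)+\sum_kc_k,\qquad c_k\in H^1_0(B(h_k(0),2r)),\quad\nabla\cdot c_k=0,\quad\|\nabla c_k\|_{L^2}\le Mr^{d/2}.\tag{5}$$

Unless stated otherwise we use units in which $r=\nu=1$. Then $M$ becomes the particle Reynolds number $\varepsilon=Mr^2/\nu$, and $\eta=\varepsilon^{-1/2}$.

Let $w=u-U$, and extend $\pi=p-P$ harmonically into each body. Then, in $\mathbb R^d$,
$$\partial_tw+U\cdot\nabla w+w\cdot\nabla U+w\cdot\nabla w-\Delta w+\nabla\pi=f=\sum_kf_k,\qquad\nabla\cdot w=0.\tag{6}$$
The measure $f_k$ has density $\partial_tu+u\cdot\nabla u+\nabla p$ in $B_k$ and surface density $-2Du\,\mathbf n$ on $\partial B_k$. Equation (3) says precisely that
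$$\langle f_k,\xi\rangle=0\quad\text{for every rigid field }\xi.\tag{7}$$
We write $|f_k|$ for the total variation. A *solution of (6)–(7)* is always understood to have $\pi$ harmonic in the bodies and $u=U+w$ satisfying (2).

Suppose that the gaps between the bodies are at least $\kappa\in(0,1]$. The constants $c$, $C$ and those implicit in $\lesssim$ depend only on $\mathcal S$ and $\kappa$, unless we say otherwise. We let $\phi\le1$ be such that
$$\#\{k:|h_k-x|\le R\}\lesssim1+\phi R^d\qquad(x\in\mathbb R^d,\ R\ge1).\tag{8}$$
This always holds with $\phi=1$. It also holds if the centres are at least $\phi^{-1/d}$ apart. We set
$$\|g\|_{ul}=\sup_x\|g\|_{L^2(B(x,1))},\qquad W=\|w\|_{ul},\qquad G=\varepsilon+\|\nabla w\|_{ul},\qquad L=W+G.$$

We need a smooth field that carries the bodies. Let $\zeta_k$ be a cut-off that moves with $B_k$, equals $1$ near it, and is supported within distance $\kappa/3$ of it. For divergence-free $g$, let $\mathcal E_kg=\operatorname{curl}(\zeta_k\psi)$, where $\psi$ is the vector potential or stream function of $g$ given by Poincaré's formula centred at $h_k$. Define
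$$b=U+\sum_k\mathcal E_k(u_k-U),\qquad\dot g=\partial_tg+b\cdot\nabla g.$$
Since $u_k$ is affine, $|\nabla u_k|\lesssim G$, and $|u_k-U|\lesssim L$ on $B(h_k,2)$. Hence $b$ is divergence-free, $b=u_k$ near $B_k$, and
$$|b-U|+|\nabla b|\lesssim L.\tag{9}$$

We use the usual dyadic decomposition (Bahouri, Chemin & Danchin 2011). For $\lambda\in2^{\mathbb Z}$, let $J_\lambda$ be the smooth Fourier cut-off equal to $1$ at frequencies below $\lambda$ and to $0$ above $2\lambda$. Let $w_\lambda=(J_\lambda-J_{\lambda/2})w$. For a large dyadic number $\ell$ we put
$$J=J_{1/\ell},\qquad v=Jw,\qquad y=w-v,\qquad q=\pi-J\pi.$$

Given a trajectory $a(t)$ of $U$, and writing $\langle x\rangle=(1+|x|^2)^{1/2}$, we define
$$\chi=\big\langle(x-a(t))/\ell^3\big\rangle^{-7/2},\qquad\|g\|^2=\int\chi|g|^2,\qquad\|f\|^2=\sum_k\chi(h_k)|f_k|^2.$$
The last notation is also used for sequences of numbers indexed by the bodies. Second derivatives inside norms are taken pointwise, off the surfaces $\partial B_k$.

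We have $|\nabla\chi|\lesssim\ell^{-3}\chi$, $|\dot\chi|\lesssim L\chi$ and $\chi(x)\lesssim\langle(x-x')/\ell\rangle^{7/2}\chi(x')$. So $J$ is bounded for $\|\cdot\|$ uniformly in $\ell$, and
$$\|g-J_{1/(2\ell)}g\|\lesssim\ell\|\nabla g\|.\tag{10}$$
If $g\in H^1_{loc}$ is piecewise $H^2$, then
$$\|g\tilde g\|^2\lesssim\|\tilde g\|_{ul}^2\,(\|g\|+\|\nabla g\|)(\|g\|+\|\nabla g\|+\|\nabla^2g\|).\tag{11}$$
This follows by summing $\|g\|_{L^\infty}^2\lesssim\|g\|_{L^6}\|g\|_{W^{1,6}}$ over unit balls and using Sobolev's inequality on each side of the surfaces.

## 3. A weighted estimate for the linearised system

In this section $y$, $q$ and $f$ are arbitrary, since we will also apply the estimate to the difference of two solutions.

**Lemma 1.** *Let $y,q\in H^1_{loc}$, with $y$ piecewise $H^2$, satisfy*
$$\dot y-\Delta y+\nabla q=f+F,\qquad\nabla\cdot y=0,$$
*where $f=\sum f_k$ and $f_k$ is a measure on $B_k$ satisfying (7). Put*
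$$E=\|y\|^2+\|\nabla y\|^2,\qquad\mathcal D=\|\nabla y\|^2+\|\nabla^2y\|^2+\|\dot y\|^2+\|\nabla q\|^2+\|f\|^2,$$
$$m_k=\|Dy\|_{W^{1,\infty}(B_k)}+\|D\dot y\|_{L^\infty(B_k)}+\|\Delta q\|_{L^2(B_k)},$$
*and suppose that $E,\mathcal D,\|q\|^2,\|F\|^2,\|m\|^2$ are integrable in time. If $\ell$ is large enough, then*
$$\frac{dE}{dt}+c\mathcal D\lesssim\|F\|^2+\|F\|\|y\|+\|m\|^2+(L+L^2)E+\ell^{-3}(\|y\|^2+\|q\|^2).\tag{12}$$
*The same holds for $\chi\equiv1$, without the last term and without the assumption on $\|q\|$.*

*Proof.* We first show that
$$\mathcal D\lesssim\|\nabla y\|^2+\|\dot y\|^2+\|F\|^2+\|m\|^2.\tag{13}$$
The second derivatives of $y$ are linear combinations of first derivatives of $Dy$. So $\|\nabla^2y\|_{L^2(B_k)}\lesssim m_k$, and the $H^{3/2}(\partial B_k)$ norm of $y$ modulo constants is controlled by $m_k+\|\nabla y\|_{L^2(B_k)}$.

We now apply the local $H^2$ estimates for the Stokes system (Galdi 2011, Sections IV.4 and IV.5), on a collar of each body and on balls covering the rest of the fluid. On each set we subtract constants from $y$ and $q$, and bound the $L^2$ norm of $q$ by the $H^{-1}$ norm of $\nabla q$. Summing with the weight bounds $\nabla^2y$ and $\nabla q$ in the fluid by the right-hand side of (13).

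In $B_k$, the norm of $\nabla q$ is controlled by the trace of $q$ modulo constants and by $\Delta q$. Finally, $f_k$ consists of the density $\dot y-\Delta y+\nabla q-F$ in $B_k$ and the jump of the normal derivative of $y$ on $\partial B_k$. The trace theorem completes the proof of (13).

Next we test the equation with $\chi(y+\dot y)$, taking the trace of $\dot y$ on $\partial B_k$ from inside the body. We have
$$\langle-\Delta y,\chi\dot y\rangle=\tfrac12\tfrac{d}{dt}\|\nabla y\|^2+O(L)\|\nabla y\|^2+O(\ell^{-3})\|\nabla y\|\|\dot y\|.$$
If $\dot y\in H^1_{loc}$, this is an integration by parts. In general one composes $y$ with the flow of $b$, which fixes the bodies, mollifies in time and passes to the limit. The terms $\dot y-\Delta y$ therefore give
$$\tfrac12\tfrac{dE}{dt}+\|\nabla y\|^2+\|\dot y\|^2+O(L)E+O(\ell^{-3})(\mathcal D+\|y\|^2).$$

The field $y+\dot y-y\cdot\nabla b$ is divergence-free. So the pressure term is at most
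$$C\ell^{-3}\|q\|\big((1+L)\|y\|+\|\dot y\|\big)+CL\|\nabla q\|\|y\|.$$

By the inequalities of Korn and Morrey, $y+\dot y$ is within $Cm_k$ of a rigid field in $L^\infty(B_k)$. Also $\chi=\chi(h_k)(1+O(\ell^{-3}))$ on $B_k$. Hence (7) gives
$$|\langle f,\chi(y+\dot y)\rangle|\lesssim\|f\|\big(\|m\|+\ell^{-3}\|y\|+\ell^{-3}\|\dot y\|\big).$$
The term with $F$ is at most $\|F\|(\|y\|+\|\dot y\|)$. Young's inequality and (13) give (12). If $\chi\equiv1$, none of the terms containing $\ell^{-3}$ occurs. ∎

## 4. Bounds that are uniform in the number of bodies

We return to a strong solution satisfying (4), (5) and (8), with $y=w-Jw$ and $q=\pi-J\pi$. We begin with the high frequencies.

**Lemma 2.** *If $\ell$ is large enough, then $E\lesssim\ell^2\mathcal D$, $E(0)\lesssim(1+\phi\ell^{3d})\varepsilon^2$, and*
$$\frac{dE}{dt}+c\mathcal D\le C(\varepsilon+\|\nabla v\|_\infty)^2+C_\ell(\phi+L+L^4)G^2.\tag{14}$$
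*Only $C_\ell$ depends on $\ell$.*

*Proof.* Since $J_{1/(2\ell)}$ annihilates $y$ and $q$, (10) gives $\|y\|^2+\|q\|^2\lesssim\ell^2\mathcal D$. Thus $E\lesssim\ell^2\mathcal D$, and the last term of (12) can be absorbed. Similarly $E\le C_\ell G^2$. The bound on $E(0)$ follows from (5) and
$$\sum_k\chi(h_k)\lesssim1+\phi\ell^{3d}.$$

Applying $1-J$ and $J$ to (6) gives
$$\dot y-\Delta y+\nabla q=f-Jf+\mathcal R,\tag{15}$$
$$\partial_tv+U\cdot\nabla v=\Delta v-\nabla J\pi+Jf-[J,U\cdot\nabla]w-J(w\cdot\nabla U+w\cdot\nabla w),\tag{16}$$
where
$$\mathcal R=(b-U)\cdot\nabla y+[J,U\cdot\nabla]w-(1-J)(w\cdot\nabla U+w\cdot\nabla w).$$
We use Lemma 1 with $F=\mathcal R-Jf$.

If $\rho$ is the kernel of $J$, then
$$[J,U\cdot\nabla]w(x)=\int\nabla\rho(x-x')\cdot(U(x')-U(x))\,w(x')\,dx'.$$
This and its gradient are $O(\varepsilon W)$. So every term of $\mathcal R$ other than $y\cdot\nabla w$ is $O(LG)$ in $\|\cdot\|_{ul}$. Applying (11) to that term, we get
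$$\|\mathcal R\|^2\le C_\ell(L^2G^2+G^3\mathcal D^{1/2}).$$
Consequently $\|\mathcal R\|^2+\|\mathcal R\|\|y\|$ is bounded by an arbitrarily small multiple of $\mathcal D$ plus $C_\ell(L^2+L^4)G^2$.

Each $f_j$ annihilates constants, so
$$|Jf(x)|\lesssim\ell^{-d-1}\sum_j|f_j|\,\langle(x-h_j)/\ell\rangle^{-d-5}.$$
By the Cauchy–Schwarz inequality and (8), $\|Jf\|^2\lesssim\ell^{-2}(\phi+\ell^{-d})\|f\|^2$. For large $\ell$, the quantity $\|Jf\|^2+\|Jf\|\|y\|$ is therefore at most a small multiple of $\mathcal D$ plus $C\phi\|\nabla y\|^2\le C_\ell\phi G^2$.

It remains to bound $m_k$. The divergence of (6) gives
$$\nabla^2J\pi=\nabla^2\Delta^{-1}\nabla\cdot J\,(f-2w\cdot\nabla U-w\cdot\nabla w).\tag{17}$$
The kernel of this operator is $O((\ell+|x|)^{-d-1})$, and its gradient is $O((\ell+|x|)^{-d-2})$. On $B_k$ we have $Dy=-D(U+v)$ and $\Delta q=-\Delta J\pi$, and also
$$\dot y=\dot u_k-(\partial_t+U\cdot\nabla)(U+v)-w\cdot\nabla(U+v),\qquad D\dot u_k=(\nabla u_k)^2.$$
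Using (4), (16), (17) and Bernstein's inequality, we obtain
$$m_k\lesssim\varepsilon+\|\nabla v\|_\infty+LG+\sum_j\frac{|f_j|}{(\ell+|h_k-h_j|)^{d+2}}.\tag{18}$$
The ratio of $\chi^{1/2}$ at $h_k$ and $h_j$ is at most $C\langle(h_k-h_j)/\ell\rangle^{7/4}$, and $7/4<2$. By Schur's test the last sum contributes at most $C\ell^{-2}\|f\|$ to $\|m\|$, and can be absorbed. Since $\|\nabla v\|_\infty\lesssim G$, the other terms are bounded by the right-hand side of (14). ∎

We turn to the low frequencies. Write $W_\lambda=\|w_\lambda\|_{ul}$ for $\lambda\le1/\ell$, and $W_{2/\ell}=\|y\|_{ul}$. Let $\mathcal F$ be the supremum of $\int_I|f_k|\,dt$ over all $k$ and all time intervals $I$ of length at most $1$.

Assume that $\min(1,t)\sup L\le1$ on the interval $[0,t]$ under consideration. For a trajectory $a$ of $U$ we have $|\dot h_k-\dot a|\lesssim L\langle h_k-a\rangle$. So on each $I$ the quantity $\langle\lambda(h_k-a)\rangle$, $\lambda\le1$, varies by a bounded factor. In particular
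$$\mathcal F^2\lesssim\sup_{a,I}\int_I\mathcal D\,dt.\tag{19}$$

**Lemma 3.** *Under this assumption, for $\lambda\le1/\ell$,*
$$\begin{aligned}\|w_\lambda(t)\|_\infty\lesssim{}&\int_0^te^{-c\lambda^2(t-s)}\Big[\varepsilon\sum_{\lambda'\le2/\ell}\min\Big(1,\frac\lambda{\lambda'}\Big)W_{\lambda'}+\min(\lambda W^2,WG)\Big]ds\\&+(\varepsilon+\mathcal F)\,\lambda(\phi+\lambda^d)\min(1+t,\lambda^{-2}).\end{aligned}\tag{20}$$

*Proof.* Fix $x$, and let $a$ be the trajectory of $U$ with $a(t)=x$. Let $\mathbb P$ be the Leray projection. Let $\psi(\cdot,s)$ be a column of the kernel of $e^{(t-s)\Delta}\mathbb P(J_\lambda-J_{\lambda/2})$, centred at $a(s)$. It is divergence-free, and
$$|\nabla^n\psi(x',s)|\lesssim e^{-c\lambda^2(t-s)}\lambda^{d+n}\langle\lambda(x'-a(s))\rangle^{-d-3},\qquad n\le2.$$
At $s=t$, $\int w\cdot\psi$ is a component of $w_\lambda(x,t)$. By (6),
$$\frac d{ds}\int w\cdot\psi=\mathcal L(w)+\int w\otimes w:\nabla\psi+\langle f,\psi\rangle,\tag{21}$$
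where
$$\mathcal L(g)=\int g\cdot\big((U-U(a))\cdot\nabla\psi\big)-(g\cdot\nabla U)\cdot\psi.$$
In the following bounds we omit the factor $e^{-c\lambda^2(t-s)}$.

We have $|\mathcal L(g)|\lesssim\varepsilon\|g\|_{ul}$. If $g$ is $w_{\lambda'}$, or $g=y$ and $\lambda'=2/\ell$, then
$$g_i=\partial_j\Psi_{ij},\qquad\Psi_{ij}=\Delta^{-1}(\partial_jg_i-\partial_ig_j),\qquad\|\Psi\|_{ul}\lesssim W_{\lambda'}/\lambda'.$$
We integrate by parts. The second derivatives of $U$ cancel because $\Psi$ is antisymmetric, and we get $|\mathcal L(g)|\lesssim\varepsilon\lambda\|\Psi\|_{ul}$. This gives the sum in (20).

The quadratic term is $O(\lambda W^2)$. It is also $O(WG)$, since it equals $-\int(w\cdot\nabla w)\cdot\psi$.

By (7), $|\langle f_k,\psi\rangle|\lesssim\lambda^{d+1}|f_k|\langle\lambda(h_k-a)\rangle^{-d-3}$. By (8), the integral of $|\langle f,\psi\rangle|$ over an interval $I$ is then $O(\mathcal F\lambda(\phi+\lambda^d))$. Summing over consecutive intervals with the exponential factor gives the term with $\mathcal F$. The initial value is estimated in the same way, since $\int c_k=0$. ∎

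We can now show that the bodies are tracers. The statement is in the original units.

**Theorem 2.** *Let (4) and (5) hold on $[0,T]$, let $N$ be arbitrary, and set $\eta=(\nu/M)^{1/2}$ and*
$$\operatorname{Err}=\sup_{t,k}|h_k(t)-X(t,h_k(0))|+\frac1M\sup_{t,x}\Big(r^{-d}\int_{B(x,r)}|u-U|^2\Big)^{1/2}.$$

**i)** *There is a constant $C_*$, depending only on $\mathcal S$, with the following property. If the initial centres are at least $r\phi^{-1/d}$ apart and*
$$e^{C_*(1+MT)}\big(\phi\log(2+\eta/r)+r/\eta\big)\le1,\tag{22}$$
*then the strong solution exists on $[0,T]$ and*
$$\operatorname{Err}\le e^{C_*(1+MT)}(r+\phi\eta).$$

**ii)** *For every $\kappa\in(0,1]$ and every value of $\varepsilon=Mr^2/\nu$ there are $\tau_0,C>0$, depending only on $\mathcal S,\kappa,\varepsilon$, with the following property. If the initial gaps are at least $\kappa r$ and $MT\le\tau_0$, then the strong solution exists on $[0,T]$ and $\operatorname{Err}\le Cr$.*

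*Proof.* We take $r=\nu=1$. In each case we first prove the bounds on the interval of existence, by a continuity argument.

*i)* Let $\tau=1+\varepsilon T$ and $\phi'=e^{3d\tau}\phi$. We will choose $\ell$, $K$, $\Gamma$ and $C_*$, in this order, depending only on $\mathcal S$. Consider an interval $[0,t_1]$ on which
$$G\le K\varepsilon,\qquad W\le\sqrt\varepsilon,\qquad|h_j-h_k|\ge(\phi')^{-1/d}\quad(j\ne k).\tag{23}$$
These inequalities are strict at $t=0$, and we show that they remain strict. For large $C_*$ the gaps exceed $1$, (8) holds with $\phi'$, and $L\le2\sqrt\varepsilon\le1$.

Let $V=\sup_t\|\nabla v\|_\infty$ and $Y=\ell(\varepsilon+V)$. For large $C_*$ the last term of (14) is at most $\varepsilon^2$. Lemma 2 and (19) then give
$$\sup_{a,t}E^{1/2}+\mathcal F\lesssim Y.\tag{24}$$

Next put $\alpha_\lambda=\max(1,(\lambda\eta)^{-1/2})$ and
$$Z=\sum_{\lambda\le2/\ell}\alpha_\lambda\sup_te^{-\Gamma\varepsilon t}W_\lambda(t).$$
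This is finite because $W_\lambda\lesssim\lambda^{d/2}\|w\|_{L^2}$ for $\lambda\le1/\ell$. We have $W\le e^{\Gamma\varepsilon t}Z$, and $\alpha_{2/\ell}=1$ for large $C_*$. By (23),
$$\min(\lambda W^2,WG)\le\varepsilon W\min(\lambda\eta,K).$$
For $\Gamma\ge1$ we also have
$$\varepsilon\int_0^te^{-(c\lambda^2+\Gamma\varepsilon)s}ds\lesssim\frac{\Gamma^{-1/2}}{\max(1,\lambda\eta)},\qquad e^{-\Gamma\varepsilon t}\min(1+t,\lambda^{-2})\lesssim\frac1{\varepsilon+\lambda^2}.$$
Summing geometric series over $\lambda\le1/\ell$ gives
$$\sum_\lambda\frac{\alpha_\lambda\min(1,\lambda/\lambda')}{\max(1,\lambda\eta)}\lesssim\alpha_{\lambda'},\qquad\sum_\lambda\frac{\alpha_\lambda\min(\lambda\eta,K)}{\max(1,\lambda\eta)}\lesssim K,\qquad\sum_\lambda\frac{\alpha_\lambda\lambda(\phi'+\lambda^d)}{\varepsilon+\lambda^2}\lesssim1+\phi'\eta.$$
Hence (20) and (24) imply $Z\lesssim K\Gamma^{-1/2}Z+Y(1+\phi'\eta)$. Taking $\Gamma$ to be a large multiple of $K^2$, we get
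$$Z\lesssim Y(1+\phi'\eta).\tag{25}$$

We return to (20) to estimate the gradient. The square bracket is $O(K\varepsilon e^{\Gamma\tau}Z)$. Moreover $t\le\tau\eta^2$, and
$$\sum_\lambda\lambda\min(t,\lambda^{-2})\lesssim\sqrt t,\qquad\sum_{\lambda\le1}\lambda^2\min(1+t,\lambda^{-2})\lesssim\log(2+t).$$
For every dyadic $R\ge\ell$, Bernstein's inequality therefore gives
$$\|\nabla J_{1/R}w\|_\infty\lesssim Y(R^{-d}+\gamma),\qquad\gamma=K\sqrt\tau e^{\Gamma\tau}(\eta^{-1}+\phi')+\phi'\log(2+\tau\eta^2).\tag{26}$$

With $R=\ell$ this reads $V\le C(\ell^{1-d}+\ell\gamma)(\varepsilon+V)$. We fix $\ell$ with $C\ell^{1-d}\le1/4$. By (22), $C\ell\gamma\le1/4$ when $C_*$ is large. Thus $V\le\varepsilon$.

Now (24) gives $G\le C\ell\varepsilon$, and we choose $K=2C\ell$. By (25) and (22),
$$W\lesssim\ell e^{\Gamma\tau}\varepsilon(1+\phi'\eta),\qquad\text{and so}\qquad W\le\sqrt\varepsilon/2.\tag{27}$$

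The velocity $\dot h_k$ is the mean of $u$ over $B_k$, so $|\dot h_k-(U+v)(h_k)|\lesssim K\varepsilon$. Since $U+v$ is $2\varepsilon$-Lipschitz,
$$\frac d{dt}|h_j-h_k|\ge-2\varepsilon|h_j-h_k|-CK\varepsilon\ge-3\varepsilon|h_j-h_k|.$$
All the inequalities in (23) thus remain strict. Finally $|\dot h_k-U(h_k)|\lesssim W+\varepsilon$, so (27) and Gronwall's inequality give the bound on $\operatorname{Err}$.

*ii)* We take $\phi=1$, fix $\ell$ as in Lemma 2 for gaps $\kappa/2$, and allow constants to depend on $\varepsilon$ and $\ell$. Suppose that on $[0,t_1]$ the gaps are at least $\kappa/2$ and $L\le K$, where $K\ge1$ and $K^6t_1\le1$.

Lemma 2 gives $\sup E+\int\mathcal D\le C$, and so $\mathcal F\le C$. For $Z=\sum_{\lambda\le2/\ell}\lambda^{-1/2}\sup_tW_\lambda$, Lemma 3 gives
$$Z\le C+Ct_1(Z+K^2).$$
For small $t_1$ we conclude that $Z\le C$ and $L\le C_0$, with $C_0$ independent of $K$. We take $K=2C_0$.

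The bodies are carried by $b$, so by (9) the gaps are at least $\kappa e^{-CKt}$. The assumed bounds therefore persist for a time depending only on $\mathcal S,\kappa,\varepsilon$. The bound on $\operatorname{Err}$ follows as before.

It remains to show, in both cases, that the solution reaches the time $T$. We apply Lemma 1 with $\chi\equiv1$ to $(w,\pi,f)$, with
$$F=(b-U-w)\cdot\nabla w-w\cdot\nabla U.$$
Here $m_k\lesssim\varepsilon+L^2$, as in the proof of (18). Since $L$ is bounded, (11) gives
$$\frac d{dt}\|w\|_{H^1}^2\le C(\|w\|_{H^1}^2+N).\tag{28}$$
So the $H^1$ norm stays bounded, and Theorem 1 continues the solution. ∎

For later use we define
$$[g]^2=\sup_a\int_0^T\|g(t)\|^2_{L^2(B(a(t),1))}\,dt,$$
where $a$ runs over the trajectories of $U$. The flow of $U$ is bi-Lipschitz, so this is equivalent to $\sup_a\int_0^T\|g\|^2dt$, with constants depending on $\ell$ and $\varepsilon T$.

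**Corollary 1.** *In either case of Theorem 2, with $r=\nu=1$, the gaps are bounded below, $\|w\|_{L^2}^2\le CN$, and*
$$\sup_tL+\sup_{t,\ \lambda\le1}\lambda^{-1/2}\|J_\lambda w\|_\infty+[\partial_tw+U\cdot\nabla w]+[\nabla^2w]+[\nabla\pi]+\sup_k\int_0^T|f_k|^2dt\le C.\tag{29}$$
*The constants depend only on $\mathcal S,\kappa,\varepsilon,T$.*

*Proof.* The $L^2$ bound follows from (28). The bounds on $Z$, $E$ and $\int\mathcal D$ give (29), apart from the contributions of $\partial_tv+U\cdot\nabla v$ and $\nabla J\pi$. By (16) it is enough to treat
$$\nabla J\pi=(1-\mathbb P)J\big(f-\nabla\cdot(w\otimes w)-2w\cdot\nabla U\big).$$
The kernel of $\nabla(1-\mathbb P)J$ is $O(\langle x\rangle^{-d-1})$, which controls the first two terms. As in Lemma 3, the dyadic block of the third at frequency $\lambda$ is bounded by
$$C\sum_{\lambda'}\min(1,\lambda/\lambda')W_{\lambda'}\le C\lambda^{1/2},$$
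and this is summable. ∎

## 5. The infinite suspension in a linear flow

From a fluid particle, at the scale of the bodies, one sees an infinite suspension in a linear flow. Let $U=A(t)x$, where $A$ is trace-free and Lipschitz in time. We call a solution of (6)–(7), with at most countably many bodies, *bounded* if its gaps are bounded below and the left-hand side of (29) is finite.

The identities (15), (16) and (21) hold for bounded solutions. So does (17), because $\nabla^2J_\lambda\pi\to0$ as $\lambda\to0$. To compare two solutions we use a change of variables of the kind introduced by Inoue & Wakimoto (1977).

**Lemma 4.** *A bounded solution is determined by $A$, the initial bodies and $w(0)$.*

*Proof.* We mark a second solution with primes. It is enough to prove equality on $[0,t_1]$, with $t_1\le1$ depending only on the bounds of the two solutions, since the argument can then be repeated. All norms are taken over this interval. Implicit constants may depend on these bounds and on $\ell$.

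*1) Change of variables.* Let
$$\delta=\sup_{t,k}\big(|h_k'-h_k|+|Q_k'-Q_k|+|\dot h_k'-\dot h_k|+|\dot Q_k'-\dot Q_k|\big).$$
This is finite because $\dot h_k-Ah_k$ and $\dot Q_k$ are bounded. The fields $b-U$ and $b'-U$ are bounded with all their spatial derivatives, and $\|b'-b\|_{C^3}\lesssim\delta$.

Let $\Phi=\mathrm{id}+\Theta$ be the flow of $b'$ composed with the inverse flow of $b$. It preserves volume, is rigid near $B_k$, and maps $B_k$ onto $B_k'$. From $\dot\Theta=b'\circ\Phi-b$ we get
$$\|\Theta\|_{C^3}\lesssim t_1\delta,\qquad\|\dot\Theta\|_{C^3}\lesssim\delta.$$

For vector fields put $g^\sharp=(\nabla\Phi)^{-1}g\circ\Phi$. This operation preserves the divergence-free condition. It acts rigidly on $f_k'$, so it also preserves (7). Define
$$z=y'^\sharp-y,\qquad\hat q=q'\circ\Phi-q,\qquad\hat f_k=f_k'^\sharp-f_k.$$
Let $E,\mathcal D,m_k$ refer to $(z,\hat q,\hat f)$, and put
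$$Y^2=\sup_a\Big(\sup_tE+\int\mathcal D\,dt\Big),\qquad Z=\sum_{\lambda\le1/\ell}\lambda^{-1/4}\sup_t\|w_\lambda'-w_\lambda\|_\infty,\qquad\Xi=Y+Z+t_1\delta.$$
These are finite by (29), and
$$\|w'-w\|_{ul}+\|w'^\sharp-w\|_{ul}+\|\nabla(w'^\sharp-w)\|_{ul}\lesssim\Xi.$$
The means of $w$ and $\nabla w$ over $B_k$ are $\dot h_k-Ah_k$ and $\dot Q_kQ_k^T-A$. Hence $\delta\lesssim\Xi$.

*2) High frequencies.* Subtracting the two equations (15) after the change of variables gives
$$\dot z-\Delta z+\nabla\hat q=\hat f-J\hat f+\hat{\mathcal R}.$$
No new surface terms arise, because $\Phi$ is rigid near the bodies. The remainder has three parts.

- The errors from transforming the left-hand side are bounded by
$$C\big(\delta|y'|+t_1\delta(|\nabla y'|+|\nabla^2y'|+|\nabla q'|)\big)\circ\Phi.$$
- The term $J(f'^\sharp)-(Jf')^\sharp$ is bounded by $Ct_1\delta\sum_j|f_j'|\langle x-h_j\rangle^{-d-1}$.
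- The last part is $\mathcal R'^\sharp-\mathcal R$. The expressions $[J,U\cdot\nabla]w$, $J(w\cdot\nabla U)$ and $J\nabla\cdot(w\otimes w)$ are locally Lipschitz maps of $w$, from $\|\cdot\|_{ul}$ into every $C^n$, so they contribute $O(\Xi)$. The terms $(b-U)\cdot\nabla y$ and $w\cdot\nabla U$ contribute $O(\Xi)$ in $\|\cdot\|_{ul}$. By (11), the contribution of $w\cdot\nabla w$ has squared weighted norm at most
$$C\Xi\mathcal D^{1/2}+C\Xi^2(1+\|\nabla^2w\|+\|\nabla^2w'\|).$$

Integrating in time, we obtain $[\hat{\mathcal R}]\lesssim t_1^{1/4}\Xi$.

On $B_k$, with $O=Q_k'Q_k^T$, we have
$$Dz=D(U+v)-O^T\big(D(U+v')\circ\Phi\big)O,\qquad\Delta\hat q=\Delta J\pi-(\Delta J\pi')\circ\Phi.$$
Thus $Dz$ is $O(\Xi)$ in $W^{1,\infty}(B_k)$, and so $|\nabla z|\lesssim\Xi$ there. Also $D\dot z=(Dz)^{\textstyle\cdot}+O(|\nabla z|)$. We differentiate the formula for $Dz$ and use (16) and (17). The terms that do not contain $f$ or $f'$ differ by $O(\Xi)$, as above. The other terms give
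$$m_k\le C\sum_j\frac{|\hat f_j|}{(\ell+|h_k-h_j|)^{d+2}}+C_\ell\Big(\Xi+t_1\delta\sum_j|f_j'|\langle h_k-h_j\rangle^{-d-2}\Big),$$
where $C$ does not depend on $\ell$.

By (10), again with $C$ independent of $\ell$,
$$\|z\|+\|\hat q\|\le C\ell\mathcal D^{1/2}+C\|y'^\sharp-y'\|+C\|q'\circ\Phi-q'\|.$$
The last two terms are $O(t_1\delta)$ in $L^2(0,t_1)$. Also $\|J\hat f\|\le C\ell^{-1}\|\hat f\|$.

We now fix $\ell$ large, apply Lemma 1, and absorb the small multiples of $\mathcal D$ as in Lemma 2. Since $E(0)=0$, Gronwall's inequality gives $Y\lesssim t_1^{1/4}\Xi$.

*3) Low frequencies.* We subtract the two identities (21) in the original variables, writing
$$\langle f_k'-f_k,\psi\rangle=\langle\hat f_k,\psi\rangle+\langle f_k'^\sharp,\psi^\sharp-\psi\rangle.$$
On $B_k$, $\nabla(\psi^\sharp-\psi)$ satisfies the same bound as $\nabla\psi$ with an extra factor $Ct_1\delta$. The proof of Lemma 3 gives
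$$Z\lesssim t_1\big(Z+\sup_t\|w'-w\|_{ul}\big)+\sup_k\int_0^{t_1}\big(|\hat f_k|+t_1\delta|f_k'|\big)dt\lesssim t_1^{1/2}\Xi.$$

Altogether $\Xi\lesssim t_1^{1/4}\Xi$. So $\Xi=0$ if $t_1$ is small. ∎

We obtain existence from finite systems, in the scaling that will be used for the limit. From now on
$$\nu=r^2.$$
Any other fixed ratio $\nu/r^2$ is reduced to this one by changing the unit of time.

Let $U^0\in C^1([0,T];H^m)$, for all $m$, solve the Euler equations, with flow map $X^0$. For small $\nu$ the Navier–Stokes solution $U^\nu$ with the same initial value exists on $[0,T]$. It converges to $U^0$ in every $C([0,T];H^m)$, and $\|U^\nu-U^0\|_{L^2}=O(\nu)$ (see Masmoudi 2007). We take $U^\nu$, with flow map $X^\nu$, as the reference flow.

We insert the bodies in a canonical way. Given a body $B$ and a divergence-free field $g$, let $c[B,g]$ minimise $\int|\nabla c|^2$ among the divergence-free fields $c\in H_0^1(\{\operatorname{dist}(\cdot,B)<\kappa r/2\})$ for which $g+c$ is rigid on $B$ and $\int x\wedge c=0$. In case i) we take $\kappa=1$.

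A competitor is $-\mathcal E_k(g-g(h_k))$, corrected by vortices supported outside $B$ to cancel its angular momentum. Hence $c[B,g]$ is linear in $Dg|_B$, is covariant under rigid motions and scaling, and satisfies $\|\nabla c\|_{L^2}\lesssim r^{d/2}\|\nabla g\|_\infty$. We take
$$u(0)=U^0(0)+\sum_kc[B_k(0),U^0(0)].\tag{30}$$

We fix $M$ so that (4) and (5) hold for all small $r$; then $\varepsilon=M$. **We assume that the parameters satisfy case i) or case ii) of Theorem 2.** These conditions do not involve $r$.

Let $\mathcal K$ be the set of configurations of bodies of size $1$ that satisfy the corresponding initial separation. They may be infinite or empty. With local convergence of the bodies, $\mathcal K$ is a compact metrisable space.

For $a\in\mathbb R^d$ and $\omega\in\mathcal K$, the *cell problem* is (6)–(7) with
$$U=A_a(t)x,\qquad A_a(t)=\nabla U^0(X^0(t,a),t),\qquad w(0)=\sum_{B\in\omega}c[B,A_a(0)x],$$
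and with initial bodies $\omega$. We fix a smooth compactly supported $\theta\ge0$ with $\int\theta=1$, and associate with any solution the stress
$$\sigma(t)=-\sum_k\theta(h_k)\mathcal M_k-\int\theta\,w\otimes w,\qquad\mathcal M_k=\int f_k\otimes(x-h_k).\tag{31}$$

The *blow-up at $a$* of a finite system with data (30) is
$$w^a(x,t)=r^{-1}(u-U^\nu)(X^\nu(t,a)+rx,t).$$
It solves (6)–(7) with the reference flow
$$U^a(x,t)=r^{-1}\big(U^\nu(X^\nu(t,a)+rx,t)-U^\nu(X^\nu(t,a),t)\big),$$
and it satisfies (29). We denote its initial configuration by $\omega_a^r$ and its stress by $\sigma_a^r$.

**Lemma 5.** *For every $(a,\omega)$ the cell problem has a unique bounded solution on $[0,T]$. Its stress $\sigma_{a,\omega}$ is bounded in $L^2(0,T)$ and is weakly continuous in $(a,\omega)$. If $r_n\to0$, $a_n\to a$ and $\omega_{a_n}^{r_n}\to\omega$, then $\sigma_{a_n}^{r_n}\rightharpoonup\sigma_{a,\omega}$ in $L^2(0,T)$.*

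*Proof.* Consider such a sequence of blow-ups. The reference flows converge to $A_a(t)x$ in $C([0,T];C^2_{loc})$, and the initial velocities converge in $L^2_{loc}$ to that of the cell problem.

By (29), $|\dot h_k|\le C\langle h_k\rangle$ and $|\dot Q_k|\le C$. So only boundedly many bodies visit a given bounded set, and along a subsequence their positions and orientations converge uniformly. The velocities are bounded in $L^\infty(0,T;H^1_{loc})\cap H^1(0,T;L^2_{loc})$, so we may assume that they converge in $C([0,T];L^2_{loc})$. We may also assume that $\nabla\pi$ and each $f_k$ converge weakly.

These convergences preserve (2), (6), (7), the harmonicity of $\pi$ in the bodies, the lower bound on the gaps and (29). They also give weak convergence of (31). The limit is thus a bounded solution of the cell problem. By Lemma 4 the whole sequence converges.

Every $(a,\omega)$ is reached in this way: place larger and larger finite parts of $\omega$, scaled by $r_n$, around $a$. This proves existence, with the uniform bound (29). The same compactness argument, applied to a sequence of cell solutions, proves continuity. ∎

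For the cell problem, up to a multiple of the identity,
$$-\mathcal M_k=\int_{\partial B_k}(2Du-\pi\,\mathrm{Id})\mathbf n\otimes(x-h_k)-\int_{B_k}(\partial_tw+U\cdot\nabla w+w\cdot\nabla u)\otimes(x-h_k).$$
So (31) consists of the stresslet, acceleration and Reynolds stress terms in the formula of Batchelor (1970).

## 6. The equations at the zero limit of the particle size

We consider configurations of bodies of size $r\to0$ that lie initially in a fixed bounded set. We say that they have *local statistics* $(\mu_a)$, a measurable family of probability measures on $\mathcal K$, if
$$\int g(a,\omega_a^r)\,da\to\iint g(a,\omega)\,d\mu_a(\omega)\,da\qquad\text{for all }g\in C_c(\mathbb R^d\times\mathcal K).\tag{32}$$
This is convergence of the tagged empirical field, as in Leblé & Serfaty (2017). By compactness, every sequence of configurations has a subsequence with local statistics.

The main example comes from a stationary ergodic law $\mu$ on $\mathcal K$. Scale a sample by $r$, and keep the bodies whose centres lie in a smooth bounded domain. By the ergodic theorem, (32) then holds almost surely. Inside the domain $\mu_a=\mu$, and outside it $\mu_a$ is concentrated on the empty configuration.

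**Theorem 3.** *Let $\nu=r^2$, take the initial velocity (30), and assume case i) or case ii) of Theorem 2. Then, uniformly on $[0,T]$,*
$$\|u-U^0\|_{L^2}+\max_k|h_k(t)-X^0(t,h_k(0))|=O(r).\tag{33}$$
*Suppose also that (32) holds, and define*
$$\Sigma(X^0(t,a),t)=\int_{\mathcal K}\sigma_{a,\omega}(t)\,d\mu_a(\omega).$$
*Then for every $t\in[0,T]$, $(u-U^0)/\nu$ converges in distributions to the solution $u_1$ of*
$$\partial_tu_1+U^0\cdot\nabla u_1+u_1\cdot\nabla U^0+\nabla p_1=\Delta U^0+\nabla\cdot\Sigma,\qquad\nabla\cdot u_1=0,\qquad u_1(0)=0.\tag{34}$$

*Proof.* We have $N=O(r^{-d})$, so Corollary 1 gives $\|u-U^\nu\|_{L^2}^2\le Cr^{d+2}N=O(r^2)$. By interpolation, $U^\nu-U^0=O(r)$ uniformly, and hence $X^\nu-X^0=O(r)$. Theorem 2 now gives (33).

The empty configuration has zero stress, by Lemma 4. So $\Sigma$ has compact support and belongs to $L^2$. Equation (34) therefore has a unique solution in $C([0,T];H^{-1})$, defined by duality.

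Fix $t$ and a divergence-free field $\psi(t)\in\bigcap_mH^m$. Let $\psi(s)$, $s\le t$, be the smooth divergence-free solution of the adjoint equation
$$\partial_s\psi+\mathbb P\big(U^0\cdot\nabla\psi-(\nabla U^0)^T\psi\big)=0.$$
Let $e=u-U^0$, and let $\mathbf f$ denote the force $f$ in the original units. Then
$$\int e(t)\cdot\psi(t)=\int e(0)\cdot\psi(0)+\int_0^t\Big(\nu\int u\cdot\Delta\psi+\langle\mathbf f,\psi\rangle+\int e\otimes e:\nabla\psi\Big)ds.\tag{35}$$
We divide by $\nu$ and consider the terms in turn.

*1) The initial and viscous terms.* Each field $c[B_k(0),U^0(0)]$ has zero mean. The symmetric part of its first moment vanishes because it is divergence-free, and the antisymmetric part vanishes by construction. Its $L^1$ norm is $O(r^{d+1})$. So the initial term is $O(Nr^{d+3})=o(\nu)$. The viscous term divided by $\nu$ tends to $\iint U^0\cdot\Delta\psi$.

*2) Localisation of the stress.* We may replace $e$ by $u-U^\nu$ in the quadratic term, with an error $O(r^3)$. With $f_k$ and $\mathcal M_k$ in the units of the blow-up, Taylor's formula and (7) give
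$$\nu^{-1}\langle\mathbf f,\psi\rangle=r^d\sum_k\big(\mathcal M_k:\nabla\psi(h_k)+O(r|f_k|)\big).$$
Since $X^\nu$ preserves volume,
$$r^{-d}\int\theta\Big(\frac{x-X^\nu(s,a)}r\Big)\,da=1.$$
We insert this identity in the last two terms of (35). After division by $\nu$, their sum is
$$-\int\!\!\int_0^t\sigma_a^r(s):\nabla\psi(X^0(s,a),s)\,ds\,da+O(r).\tag{36}$$
The error estimate uses $r^d\sum_k\int|f_k|\,ds+\nu^{-1}\|u-U^\nu\|_{L^2}^2\le C$. This bound also gives $\iint|\sigma_a^r|\,ds\,da\le C$.

*3) Averaging.* The gradient $\nabla\psi$ tends to zero at infinity, uniformly in time. So large $a$ make a uniformly small contribution to (36). By Lemma 5 the function
$$g(a,\omega)=\int_0^t\sigma_{a,\omega}(s):\nabla\psi(X^0(s,a),s)\,ds$$
is continuous.

The inner integral in (36) differs from $g(a,\omega_a^r)$ by $o(1)$, uniformly for $a$ in bounded sets. Otherwise we could extract a sequence with $a_n\to a$ and $\omega_{a_n}^{r_n}\to\omega$ that contradicts Lemma 5. By (32), the expression (36) therefore tends to $-\iint\Sigma:\nabla\psi$.

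We have shown that
$$\nu^{-1}\int e(t)\cdot\psi(t)\to\int_0^t\!\!\int\big(U^0\cdot\Delta\psi-\Sigma:\nabla\psi\big)=\int u_1(t)\cdot\psi(t),$$
and the result follows. ∎

Case ii) places no restriction on the concentration beyond the gaps $\kappa r$. Case i) covers any smooth Euler flow on any given interval, if $\nu/r^2$ is a sufficiently large constant and then $\phi$ is sufficiently small. Indeed, the change of time unit leaves $MT$ unchanged and makes $M$ small.

Finally we check that $\Sigma$ is non-trivial and contains the formula of Einstein (1906).

**Proposition 1.** *In case i), let the bodies be balls of radius $r$, and let $\mu_a$ be stationary with volume fraction $\bar\phi$. Suppose that $MT$ stays bounded and that $\phi\log(2+1/M)+M/\phi\to0$. Then, for every symmetric trace-free matrix $H$ and uniformly in $t\le T$,*
$$\int_0^t\big(\Sigma-(d+2)\bar\phi\,DU^0\big)(X^0(s,a),s):H\,ds=o(\phi).$$

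*Proof.* We work with the cell solution, which inherits (23)–(27) with $\varepsilon=M$. Thus the centres stay at least $c\phi^{-1/d}$ apart, and
$$W\lesssim\varepsilon+\phi\sqrt\varepsilon,\qquad\int_0^T|f_k|\,dt\lesssim1,\qquad\|\nabla J_{1/R}w\|_\infty\lesssim\varepsilon(R^{-d}+o(1)).$$
The Reynolds stress contributes $O(TW^2)=O(\varepsilon+\phi^2)=o(\phi)$.

Let $B$ be the unit ball, and let
$$\xi=-(d+2)(-\Delta)^{-1}\mathbb P\,\nabla\cdot(H1_B)$$
be the classical stresslet flow. Inside $B$, the first two Newtonian potentials of $1_B$ have leading terms $-|x|^2/(2d)$ and $|x|^4/(8d(d+2))$. It follows that $\xi=Hx$ in $B$.

The Fourier transform of $\nabla\xi$ is bounded, so $|\nabla J_{1/R}\xi|\lesssim R^{-d}$. The field $\xi_R=\xi-J_{1/R}\xi$ is Lipschitz and divergence-free, and it decays rapidly together with its gradient.

Testing (6) with $\xi_R(x-h_k)$ gives
$$\langle f,\xi_R\rangle=\frac d{dt}\int w\cdot\xi_R+(d+2)\int_{B_k}H:\nabla(w-J_{1/R}w)+O_R(\varepsilon W+W^2).$$
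On $B_k$ we have $H:\nabla w=-H:A_a$, and $\langle f_k,\xi_R\rangle=\mathcal M_k:H+O(R^{-d}|f_k|)$. For fixed $R$, the other bodies contribute $o(1)$ after integration in time. Letting $R\to\infty$ last, we obtain
$$\int_0^t\big(\mathcal M_k+(d+2)|B|A_a\big):H\,ds=o(1),\tag{37}$$
uniformly in $k$, $\omega$ and $t$.

By Lemma 4, translating $\omega$ by $z$ translates the solution at time $s$ by $\nabla_aX^0(s,a)z$. This linear map has determinant one. Insert $1=\int\theta(h_k(0)-z)\,dz$ in the first term of (31) and use stationarity. This shows that $\theta(h_k(s))$ may be replaced by $\theta(h_k(0))$ under the expectation.

The expectation of $|B|\sum_k\theta(h_k(0))$ is $\bar\phi\lesssim\phi$. The result now follows from (37). ∎

The viscosity is thus multiplied by $1+\frac52\bar\phi$ in three dimensions and by $1+2\bar\phi$ in two, up to $o(\phi)$ in this time-averaged sense. The limit $N\to\infty$ has been taken before the dilute limit.

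## 7. Conclusion

We have shown that separated, neutrally buoyant, freely rotating bodies follow the flow, with errors that do not grow with their number. At fixed volume fraction and fixed particle Reynolds number we have also identified their collective effect, which is Batchelor's stress for a microstructure that evolves with the flow.

Three restrictions remain. The bodies must be separated initially, because the constants in Lemma 1 degenerate near contact. At high concentration the result is local in time. Finally, at fixed volume fraction our method needs $\eta/r$ to stay bounded, so that the particle stress, like the viscous stress, enters as a correction of order $\nu$. The limit with both $\nu$ and $\phi$ fixed is not covered, since the logarithm in (22) then diverges.
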